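\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hu}{\overline{H}}
\newcommand{\Hl}{\underline{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hyp}[1]{\textup{($\mathbf{H}_{#1}$)}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Chaotic random attractors for weakly damped systems\\ under fractional noise}
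\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A strong Lyapunov function produces a global random attractor for a differential equation under fractional noise, but it does not decide whether this attractor is a point or a chaotic set. We prove that the attractor is chaotic for weakly damped quadratic systems whose nonlinearity conserves energy and volume. Examples are the Lorenz-96 model and the Galerkin Navier--Stokes equations in two and three dimensions. For small damping $\nu$, the top Lyapunov exponent is at least $c\nu^\theta$ with $\theta<1$. The noise is an additive fractional Brownian motion. Its Hurst index lies in $(\frac13,\frac12]$ if the noise is non-degenerate, and near $\frac12$ if the noise only satisfies a bracket condition on the state space. No H\"ormander condition on the projective bundle is needed. For non-degenerate noise with Hurst index in $[\frac5{12},\frac12]$, an arbitrary deterministic force is allowed. We also show that, for all parameter values, the exponent of the Lorenz system with non-degenerate Brownian noise tends to infinity with the noise intensity. The proofs combine an entropy inequality for covectors with an explicit shear coordinate.
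\end{abstract}

\section{Introduction}

The long time behaviour of a dissipative equation
\begin{equation}\label{ode}
\dot y_t=f(y_t),\qquad y\in\R^d,
\end{equation}
is usually analysed in two steps. First, a Lyapunov function confines the solutions and produces a global attractor. Second, the linearized flow decides whether nearby solutions on this attractor merge or separate. Consider now the perturbed equation
\begin{equation}\label{sde}
dy_t=f(y_t)\,dt+\kappa g\,dX_t,
\end{equation}
where $\kappa>0$, the matrix $g\in\R^{d\times m}$ has columns $g_1,\dots,g_m$, and $X$ is a fractional Brownian motion with Hurst index $H$. For $H\neq\frac12$ the solution is not a Markov process. The first step has nevertheless been carried out by Duc and Jost \cite{DJ}. They show that a \emph{strong Lyapunov function} for $f$ yields a random dynamical system $\varphi$ with a global pullback attractor $\cA(\omega)$. One of their examples is the Lorenz system with additive noise.

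The second step remains. Additive noise often collapses an attractor to a single random point, see \cite{CF,FGS} and, for fractional noise, \cite{BGV}. An existence theorem therefore does not even tell us whether the random Lorenz attractor is more than a point. The relevant quantity is the top Lyapunov exponent. We fix any non-degenerate Gaussian initial value $y_0$ independent of $X$, denote by $J_t$ the Jacobian matrix of $\varphi(t,\omega)$ at $y_0$, and set
\begin{equation}\label{lambda}
\lambda:=\liminf_{t\to\infty}\frac1t\,\E\log\|J_t\|.
\end{equation}
If $\lambda>0$, then the system has an ergodic invariant measure with exponent at least $\lambda$, and $\cA(\omega)$ contains curves (Theorem \ref{attractor}).

Lower bounds for $\lambda$ are hard to obtain because the flow contracts volume. For Brownian noise they are known in planar models with shear \cite{BG,CE}. For the Lorenz system with noise in the third coordinate only, strong noise destabilizes the invariant axis \cite{CZH}. The main general result concerns the equation
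\begin{equation}\label{fluid}
du_t=\big(F(u_t)-\nu Au_t+h\big)dt+g\,dX_t,
\end{equation}
where $F$ is homogeneous quadratic and conserves energy and volume, $A$ is positive definite, and $h$ is a constant force. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} prove for $H=\frac12$ and $h=0$ that $\lambda/\nu\to\infty$ as $\nu\to0$, provided that the process of positions and tangent directions satisfies H\"ormander's condition. They verify this projective condition for the Lorenz-96 model. For the two-dimensional Galerkin Navier--Stokes equations with a large truncation, it is verified in \cite{BPS} with the help of computer algebra. The argument proceeds by compactness and gives no rate. It also relies on the Markov property and on the balance between noise and damping, which a force $h\ne0$ destroys.

The main contribution of this paper is a lower bound that goes beyond these restrictions. We prove that
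\begin{equation}\label{power}
\lambda\ge c\,\nu^{\theta}\quad\text{for all small }\nu,\text{ with some }\theta<1,
\end{equation}
under a bracket condition on $\R^d$ alone. For non-degenerate Brownian noise we obtain $\theta=\frac25$ if $h=0$, and $\theta=\frac45$ for arbitrary $h$. To our knowledge, the rate, the force, the weaker hypothesis and the application to three-dimensional fluids are new already for $H=\frac12$, and no positivity result for \eqref{fluid} was known for $H\neq\frac12$.

The proof starts from a simple observation. Transport a \emph{covector} $\eta$ by the flow of $F$, and put $a=\langle\eta,y\rangle$ and $b=\langle\eta,F(y)\rangle$. Invariance under time shifts and the homogeneity of $F$ give
\begin{equation}\label{idea}
\dot b=0,\qquad \dot a=-b .
\end{equation}
Thus $a/b$ moves with unit speed, and every invariant probability measure for $(y,\eta/|\eta|)$ lives on $\{b=0\}$. On the other hand, if $\lambda$ is small, then the noise can create only little entropy. This forces the law of $(y,\eta/|\eta|)$ to be regular, and a regular law cannot concentrate on $\{b=0\}$.

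The idea that homogeneity creates shear comes from \cite{BBPS}. So does the use of Fisher information, which continues the entropy method of \cite{Fur,Led,Bax}. The new step is the passage to covectors. It turns the shear into the explicit coordinate $a/b$, so that compactness can be replaced by one test function. To reach fractional noise we write $X$ as a superposition of Ornstein--Uhlenbeck processes, following \cite{CC,HS}, and keep all estimates independent of their number.

After a change of scale, \eqref{fluid} and the Lorenz system both take the form \eqref{sde} with
\begin{equation}\label{drift}
f=F+\eps P
\end{equation}
and small $\eps,\kappa$. We write $[U,Y]=DY\,U-DU\,Y$ and impose the following assumptions.

\medskip
\hyp{F} $F$ is a polynomial vector field of degree at most two with $\langle y,F(y)\rangle=0$ and $\dv F=0$. There is an affine vector field $E$ with $[E,F]=F$.

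\smallskip
\hyp{P} $P$ is affine, $|P(0)|+\|DP\|\le d_1$ and $\langle y,P(y)\rangle\le d_1-d_2|y|^2$ for some $d_1,d_2>0$.

\smallskip
\hyp{g} For some $k\geq1$, the fields $[U_1,[U_2,\dots,[U_j,F]\dots]]$ with $0\le j\le k$ and $U_i\in\{F,g_1,\dots,g_m\}$ span $\R^d$ at every point.

\smallskip
\hyp{X} $X$ is an $m$-dimensional fractional Brownian motion with $H\in(\frac13,\frac23)$.

\medskip
Assumption \hyp{X} is in force throughout, and we put $\Hl=\min\{H,\frac12\}$ and $\Hu=\max\{H,\frac12\}$. Theorem \ref{main} provides an explicit $\gamma<1/\Hu$ and a constant $c>0$ such that
\[
\lambda\ge c\,\kappa^\gamma\qquad\text{whenever}\qquad (\eps/c)^{1/\gamma}\le\kappa\le c\,\eps^{\Hu}.
\]
It applies for all $H\in(\frac13,\frac12]$ if $g$ has rank $d$, and for $H$ in a neighbourhood of $\frac12$ in general. Corollary \ref{fluidcor} deduces \eqref{power}, and Examples \ref{fluidrev} and \ref{lorenzrev} treat the Lorenz-96, Navier--Stokes and Lorenz systems. Theorem \ref{lorenzthm} shows that the random Lorenz attractor is chaotic under strong non-degenerate Brownian noise, whatever the parameters.

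The results have limits. We treat only additive noise, and the constants depend on $d$, so nothing follows for the untruncated Navier--Stokes equations. For degenerate noise the admissible interval of Hurst indices is very short. We do not expect our exponents to be optimal.

\section{Conservative drifts with a scaling symmetry}

Let $\cM=\R^d\times S^{d-1}$. We extend functions $G(x,\eta)$ on $\cM$ to all $\eta\neq0$ as homogeneous functions of degree zero, and $\nabla$ denotes the gradient in $x$. A vector field $U$ on $\R^d$ acts on points and covectors through its lift
\[
\hat U=U(x)\cdot\nabla-\big(DU(x)^{\rm T}\eta\big)\cdot\nabla_\eta .
\]
In particular $\hat g_j$ is a derivative in $x$, and we write $\hat gG=(\hat g_1G,\dots,\hat g_mG)$. A direct computation gives
\begin{equation}\label{lift}
\hat U\langle\eta,Y(x)\rangle=\langle\eta,[U,Y](x)\rangle .
\end{equation}
For the drift \eqref{drift} we define
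\[
a=\langle\eta,E(x)\rangle,\qquad b=\langle\eta,f(x)\rangle .
\]
By \eqref{lift} and \hyp{F}, the relations \eqref{idea} become
\begin{equation}\label{shear}
\hat fb=0,\qquad \hat fa=-b+\eps\langle\eta,P+[P,E]\rangle,\qquad \hat f|\eta|^2=-2\langle\eta,\nabla b\rangle .
\end{equation}

If $F$ is homogeneous quadratic, one can take $E(y)=y$. Assumption \hyp{g} is also easy to check. We say that $F$ has \emph{no linear first integral} if $\langle\eta,F(\cdot)\rangle\not\equiv0$ for every $\eta\ne0$.

\begin{proposition}\label{criterion}
Assume \hyp{F} and \hyp{P}.

(i) If $g$ has rank $d$, then \hyp{g} holds if and only if $F$ has no linear first integral. In that case, for every compact $K\subset\R^d$ there is $c_0>0$ such that for all small $\eps$
\begin{equation}\label{nondeg}
|\nabla b|+\|\nabla^2b\|\ge c_0\quad\text{on }K\times S^{d-1}.
\end{equation}

(ii) Let $F$ be homogeneous quadratic with no linear first integral. Suppose that $\R^d$ is the only subspace that contains the range of $g$ and is closed under the bilinear map $D^2F$. Then \hyp{g} holds.
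\end{proposition}

\begin{proof}
(i) If $\langle\eta,F\rangle\equiv0$, then by induction $\eta$ annihilates all fields in \hyp{g}. Conversely, suppose that there is no linear first integral. Energy conservation forces $F(0)=0$, so $\langle\eta,F\rangle$ is a non-constant polynomial of degree at most two for each $\eta\neq0$. At every point, one of its first or second derivatives is therefore non-zero. This gives \hyp{g} with $k=2$, and \eqref{nondeg} follows by compactness.

(ii) By the Jacobi identity, the fields in \hyp{g}, taken over all $k$, span an ideal in the Lie algebra generated by $F,g_1,\dots,g_m$. For constant fields we have $[e,[e',F]]=D^2F(e,e')$. Hence the algebra contains all constant fields, and the ideal contains all vectors $D^2F(e,e')$. These span $\R^d$ because there is no linear first integral.
\end{proof}

\subsection{Fluid models}

\begin{example}[Lorenz-96]\label{l96}
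Let $F_j(u)=(u_{j+1}-u_{j-2})u_{j-1}$, with indices modulo $d\ge4$. This field conserves energy and volume. The monomial $u_{j-2}u_{j-1}$ occurs only in $F_j$, so there is no linear first integral and $D^2F(e_{j-2},e_{j-1})=-e_j$. Thus \hyp{g} holds as soon as the range of $g$ contains two consecutive basis vectors.
\end{example}

\begin{example}[Galerkin Navier--Stokes equations]\label{gns}
Let $F$ be the Euler nonlinearity on the standard torus of dimension $D\in\{2,3\}$, truncated to the wave vectors $0<|\mathbf k|_\infty\le n$, where $n\ge2$. It conserves energy and volume. Up to a constant, two modes with wave vectors $\mathbf p,\mathbf q$ and amplitudes $v\perp\mathbf p$, $w\perp\mathbf q$ contribute to the mode $\mathbf k=\mathbf p+\mathbf q$ the projection of
\[
(v\cdot\mathbf q)\,w+(w\cdot\mathbf p)\,v
\]
onto $\mathbf k^\perp$. Suppose that $\mathbf p$ and $\mathbf q$ are not parallel and have different lengths. If $v$ and $w$ lie in the plane of $\mathbf p$ and $\mathbf q$, the projection lies in that plane and is proportional to $|\mathbf q|^2-|\mathbf p|^2\ne0$. If $D=3$ and $w$ is normal to the plane, we obtain the normal direction. So these contributions span $\mathbf k^\perp$.

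Every admissible $\mathbf k$ is such a sum of admissible vectors. Indeed, by symmetry we may assume $k_1\ge\dots\ge k_D\ge0$. Then $\mathbf p=e_D$ works, except for $(1,1)=(-1,0)+(2,1)$. Hence $F$ has no linear first integral. Assumption \hyp{g} therefore holds if all modes are forced. It also holds for every set of forced modes that generates all others as in Proposition \ref{criterion}(ii). Such generating sets of a few low modes are exhibited in \cite{EM,Rom}.
\end{example}

\subsection{The Lorenz system}

\begin{example}\label{lorenzex}
For parameters $\sigma,\rho,\beta>0$, the Lorenz system is
\begin{equation}\label{lorenz}
\dot u_1=\sigma(u_2-u_1),\qquad \dot u_2=u_1(\rho-u_3)-u_2,\qquad \dot u_3=u_1u_2-\beta u_3 .
\end{equation}
We use a scaling familiar from the study of large Rayleigh numbers \cite{Rob}. For $R\ge\sqrt\rho$ put $u=(Ry_1,\,R^2y_2,\,\rho+R^2(y_3+\sigma))$ and use $Rt$ as the new time. The drift takes the form \eqref{drift} with $\eps=1/R$ and
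\[
F=\big(\sigma y_2,\,-y_1(y_3+\sigma),\,y_1y_2\big),\qquad
P=-\big(\sigma y_1,\,y_2,\,\beta(y_3+\sigma+\rho R^{-2})\big).
\]
Assumption \hyp{F} holds with $E=(y_1,2y_2,2(y_3+\sigma))$, and \hyp{P} holds uniformly in $R$ and $\rho\le R^2$. There is no linear first integral, so \hyp{g} holds for every $g$ of rank three.
\end{example}

\section{Lyapunov exponents and chaotic attractors}

We first consider any polynomial vector field $f$ of degree at most two such that
\begin{equation}\label{class}
\dv f\equiv-\tau,\qquad \sup_y\big(\langle y,f(y)\rangle+\delta_0|y|^2\big)<\infty
\end{equation}
for some $\tau,\delta_0>0$. The drift \eqref{drift} is of this type, with $\tau\le dd_1\eps$.

The function $V(y)=\sqrt{1+|y|^2}$ satisfies $\langle\nabla V,f\rangle\le C-\delta_0V$ and $\|D^2V\|\le C/V$. By \cite[Theorem 5]{DJ} it is a strong Lyapunov function for additive noise. By \cite[Theorems 9 and 15, Remark 10]{DJ}, equation \eqref{sde} then generates a continuous random dynamical system with a global pullback attractor $\cA$, and there are $C,\delta>0$ and $p>1/H$ such that
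\begin{equation}\label{apriori}
V(y_t)\le e^{-\delta t}V(y_0)+C\sum_{0\le j<t}e^{-\delta(t-j)}\big(1+\|X\|^p_{p\text{-var},[j,j+1]}\big).
\end{equation}
In particular all moments of $y_t$ are bounded in time, and $\lambda$ is finite. The next result explains what $\lambda>0$ means for the dynamics. Its proof uses standard tools and is given in the Appendix.

\begin{theorem}\label{attractor}
Assume \eqref{class} and $\lambda>0$. Then $\varphi$ has an ergodic invariant measure whose top Lyapunov exponent is at least $\lambda$. Almost surely $\cA(\omega)$ contains a non-trivial $C^1$ curve. If $H=\frac12$ and the Markov process \eqref{sde} has a unique stationary law, as it does when $g$ has rank $d$, then the top exponent of this law is at least $\lambda$.
\end{theorem}

\subsection{An entropy inequality}

The following proposition turns an upper bound for $\lambda$ into two properties of a random point $(x,\eta)\in\cM$. Its law is regular in the forced directions, and it is almost invariant under $\hat f$. We write $\|\cdot\|_2$ for the $L^2$ norm with respect to this law, and $Y_j=Df\,g_j$.

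\begin{proposition}\label{entropy}
Assume \eqref{class}, and let $\iota>0$ satisfy
\begin{equation}\label{iota}
\iota\ge d(d-1)\lambda+d\tau .
\end{equation}
There is a weak limit point $\pi$ of the measures $\frac1T\int_0^T{\rm Law}(y_t)\,dt$, $T\to\infty$, such that the following holds for all $G\in C_c^\infty(\cM)$, with $C$ depending only on $H$ and $m$.

(i) Let $H\le\frac12$ and $M\ge\max\{1,2\iota\}$. There is a random point $(x,\eta)$, not depending on $G$, which can be coupled with $y\sim\pi$ so that $\E|x-y|\le C\kappa\|g\|$, and which satisfies
\begin{align}
|\E\,\hat g_jG|&\le C\kappa^{-1}\iota^{H}\|G\|_2,\label{reg}\\
|\E\,\hat fG|&\le C\kappa\iota^{\frac12}\Big(M^{\frac12-H}\|\hat gG\|_2+M^{-\frac12-H}\sum_j\|\hat Y_jG\|_2\Big)+C\kappa^2\|g\|^2\|D^2f\|\,\|\nabla G\|_2 .\label{flux}
\end{align}
If $H=\frac12$, then $x\sim\pi$ and only the term with $\hat gG$ is present in \eqref{flux}.

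(ii) Let $H>\frac12$ and $\iota\le1$. There is a random point $(x,\eta)$ with $x\sim\pi$ such that
\begin{align}
|\E\,\hat g_jG|&\le C\big(\kappa^{-1}\iota^{\frac12}t^{\frac32-H}+\iota^{1-H}\big)\quad\text{if }|G|\le t\le1\text{ and }|\hat fG|,|\hat gG|\le1,\label{reg2}\\
|\E\,\hat fG|&\le C\kappa\iota^{1-H}\|\hat gG\|_2 .\label{flux2}
\end{align}

(iii) If $G$ does not depend on $\eta$, then $\iota$ can be replaced by $\tau$ in \eqref{flux} and \eqref{flux2}.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We truncate $f$ and replace $X$ by the Markovian approximation of Appendix \ref{setting}. This approximation is built from finitely many independent stationary processes $dZ^i=-\mu_iZ^idt+\sqrt{2\mu_i}\,dW^i$ in $\R^m$, with weights $c_i>0$. The noise is
\[
\sum_ic_i(Z^i_t-Z^i_0)\quad\text{if }H\le\tfrac12,\qquad\quad \int_0^t\xi_s\,ds\ \text{ with }\ \xi=\sum_ic_iZ^i\quad\text{if }H>\tfrac12 .
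\]
The measure $\sum c_i^2\delta_{\mu_i}$ discretizes a multiple of $\mu^{-1-2H}d\mu$ if $H<\frac12$, and a multiple of $\mu^{1-2H}d\mu$ if $H>\frac12$. If $H=\frac12$, there is a single term, with $\mu_1\to0$ and $\mu_1c_1^2=\frac12$.

Let $\eta_0$ be uniform on the sphere and independent of everything else, and let $\eta_t$ be the direction of $J_t^{-\rm T}\eta_0$. Then $(y,\eta,(Z^i))$ is a Markov process with generator
\begin{equation}\label{generator}
\cL=\hat f+\one_{H>\frac12}\,\kappa\,\xi\cdot\hat g+\sum_i\mu_i(D_i-Z^i)\cdot D_i,\qquad D_i=\nabla_{Z^i}+\one_{H\le\frac12}\,\kappa c_i\hat g .
\end{equation}
Denote by $\E_T$ the expectation at a time chosen uniformly in $[0,T]$. Within this proof, $L^2$ norms refer to $\E_T$. We first remove the approximation. We then let $T\to\infty$ along a sequence that realizes the lower limit in \eqref{lambda} and along which the averaged laws of $y_t$ converge to some $\pi$. The symbol $o(1)$ refers to this double limit.

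We have $\|J_T^{-1}\|\le\|J_T\|^{d-1}/\det J_T$ and $\det J_T=e^{-\tau T}$ for the original equation. Lemma \ref{fisher} and \eqref{iota} therefore provide random vectors $S_i$ such that
\begin{equation}\label{ibp}
\E_T[Z^i\Gamma]=\E_T[D_i\Gamma]+\E_T[S_i\Gamma],\qquad \sum_i\mu_i\,\E_T|S_i|^2\le\iota+o(1)
\end{equation}
for smooth $\Gamma$ whose derivatives grow polynomially. By the Cauchy--Schwarz inequality, for any weights $w_i$,
\begin{equation}\label{cs}
\Big|\sum_iw_i\,\E_T[S_i\Gamma]\Big|\le\Big(\sum_i\frac{w_i^2}{\mu_i}\Big)^{\frac12}\big(\iota+o(1)\big)^{\frac12}\|\Gamma\|_2 .
\end{equation}
We also use that $\E_T\cL\Gamma=(\E\Gamma_T-\E\Gamma_0)/T=o(1)$ for the functions $\Gamma$ below. By Lemma \ref{fisher} and \eqref{apriori}, the resulting inequalities pass to the limit along a subsequence. From now on we omit the terms $o(1)$.

\smallskip
\textbf{Step 2.} Let $H<\frac12$. Put $Z=\sum_{\mu_i>M}c_iZ^i$ and $x=y-\kappa gZ$. The vector $Z$ is Gaussian with $\E|Z|^2\le CM^{-2H}$, which gives the coupling. For $G=G(x,\eta)$ we have
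\[
D_iG=0\quad\text{if }\mu_i>M,\qquad D_iG=\kappa c_i\hat gG\quad\text{if }\mu_i\le M .
\]
Multiply the identity in \eqref{ibp} by $c_i$ and sum over $\iota\le\mu_i\le2\iota$. With $v=\sum_{\iota\le\mu_i\le2\iota}c_i^2\asymp\iota^{-2H}$, we obtain from \eqref{cs} that $\kappa v\,|\E_T\hat g_jG|\le2v^{1/2}\|G\|_2$. This is \eqref{reg}. Summing instead over $\mu_i>M$ gives
\begin{equation}\label{decor}
|\E_T[ZG]|\le C\iota^{\frac12}M^{-\frac12-H}\|G\|_2 .
\end{equation}
Next let $f_Z=f(\cdot+\kappa gZ)$. Then $\cL G=\hat f_ZG+\kappa\sum_{\mu_i\le M}\mu_ic_i(D_i-Z^i)\cdot\hat gG$. Since $\sum_{\mu_i\le M}\mu_ic_i^2\le CM^{1-2H}$, \eqref{ibp} and \eqref{cs} give
\begin{equation}\label{fluxZ}
|\E_T\hat f_ZG|=\kappa\Big|\sum_{\mu_i\le M}\mu_ic_i\,\E_T[S_i\cdot\hat gG]\Big|\le C\kappa\iota^{\frac12}M^{\frac12-H}\|\hat gG\|_2 .
\end{equation}
In the limit the drift is quadratic again, so that
\[
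f_Z=f+\kappa\sum_jZ_jY_j+\tfrac12\kappa^2D^2f(gZ,gZ).
\]
We apply \eqref{decor} to $\hat Y_jG$ and use $\E|Z|^4\le C$ for the last term. Together with \eqref{fluxZ} this proves \eqref{flux}.

If $H=\frac12$, we take $Z=0$, and \eqref{fluxZ} holds as before. Moreover
\[
\kappa|\E_T\hat g_jG|\le c_1^{-1}\big(1+\sqrt{\iota/\mu_1}\big)\|G\|_2 ,
\]
and the factor on the right tends to $\sqrt{2\iota}$.

\smallskip
\textbf{Step 3.} Let $H>\frac12$ and $x=y$. The part of $\xi$ with $\mu_i<\iota$ has $L^2$ norm at most $C\iota^{1-H}$, and $\sum_{\mu_i\ge\iota}c_i^2/\mu_i\le C\iota^{1-2H}$. Hence \eqref{ibp} and \eqref{cs} give, for vector valued $\Gamma$,
\begin{equation}\label{xi}
\E_T[\xi\cdot\Gamma]=\sum_{\mu_i\ge\iota}c_i\,\E_T[D_i\cdot\Gamma]+O\big(\iota^{1-H}\|\Gamma\|_2\big).
\end{equation}
For $\Gamma=\hat gG$ the sum vanishes, and $\E_T\cL G=0$ yields \eqref{flux2}.

Now let $I$ be the set of indices with $1/t\le\mu_i\le2/t$. Put $\zeta=\sum_{I}c_iZ^i_j$ and $v=\sum_Ic_i^2\asymp t^{2H-2}$. The identity $\E_T\cL(\zeta G)=0$ reads
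\[
\kappa\,\E_T[\xi\cdot\zeta\,\hat gG]=\sum_Ic_i\mu_i\,\E_T[Z^i_jG]-\E_T[\zeta\,\hat fG].
\]
By \eqref{ibp} and \eqref{cs}, both terms on the right are at most $C(v\iota t)^{1/2}$ in absolute value. By \eqref{xi}, the left side equals $\kappa v\,\E_T\hat g_jG+O(\kappa\iota^{1-H}v^{1/2})$. Dividing by $\kappa v$ gives \eqref{reg2}.

Finally, for functions that do not depend on $\eta$, Lemma \ref{fisher} gives \eqref{ibp} with $\tau$ in place of $\iota$. Repeating the proofs of \eqref{flux} and \eqref{flux2}, with the sum in \eqref{xi} split at $\tau$, gives (iii).
\end{proof}

\subsection{Shear and the main theorem}

In this subsection $f=F+\eps P$, and \hyp{F} and \hyp{P} hold. Constants depend only on $F,E,g,H,d_1,d_2$. We need three auxiliary results. The first says that a fixed part of the mass stays in a fixed ball.

\begin{lemma}\label{mass}
There are $c_*,p_0,R_0>0$ with the following property. If $\kappa\le c_*\eps^{\Hu}$ and $\eps\le\iota\le\frac12$, then each random point of Proposition \ref{entropy} satisfies $\bP(|x|\le R_0)\ge p_0$.
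\end{lemma}

\begin{proof}
If $H\le\frac12$, take $M=1$ first. Let $\psi\in C_c^\infty([0,\infty))$ satisfy $0\le\psi\le1$ and $\psi=1$ near zero. Let $G$ be the compactly supported radial function with $\nabla G=\psi(|x|)\,x/(1+|x|^2)$. Then $F\cdot\nabla G=0$, and $\nabla G$ and $\hat Y_jG$ are bounded independently of $\psi$. We apply Proposition \ref{entropy}(iii), use $\tau\le C\eps$, and let $\psi\uparrow1$. This gives
\[
\eps\Big(d_2-\E\frac{d_1+d_2}{1+|x|^2}\Big)\le-\eps\,\E\frac{\langle x,P(x)\rangle}{1+|x|^2}\le C\kappa\eps^{1-\Hu}+C\kappa^2\le Cc_*\eps .
\]
For small $c_*$ we obtain $\E(1+|x|^2)^{-1}\ge4p_0$, where $p_0=d_2/(8d_1+8d_2)$. The function $(1+|x|^2)^{-1}$ is Lipschitz, and the points for different $M$ are coupled to the same $\pi$. So for every $M$ this expectation is at least $4p_0-C\kappa\ge2p_0$. The claim follows with $R_0=p_0^{-1/2}$.
\end{proof}

Let $K=\{|x|\le2R_0\}$. We measure the concentration on $\{b=0\}$ by
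\[
q(t):=\E\Big[\one_K\,\frac{t^2}{t^2+b^2}\Big].
\]
The second result provides the test function. It is a regularization of $a/b$.

\begin{lemma}\label{test}
Let $\eps\le1$ and $0<s\le\ell\le1$. There is a smooth function $G$ supported in $K\times S^{d-1}$ with
\begin{equation}\label{Gbounds}
\|G\|_{C^1}\le\frac{C}{\ell s},\qquad |\nabla G|\le C\,\one_K\Big(\frac1s+\frac{|\nabla b|}{\ell\sqrt{s^2+b^2}}\Big),
\end{equation}
such that every random point with $\bP(|x|\le R_0)\ge p_0$ satisfies
\begin{equation}\label{lower}
|\E\,\hat fG|\ge p_0-Cq(\ell)-\frac1\ell\,\E\Big[\one_K\frac{s^2|\nabla b|}{s^2+b^2}\Big]-\frac{C\eps}{s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth radial cutoff, with values in $[0,1]$, that equals one for $|x|\le R_0$ and is supported in $K$. Put
\[
\Delta=b^2+\ell^2a^2+s^2|\eta|^2,\qquad G_0=\frac{ab}{\Delta},\qquad G=\chi G_0 .
\]
On $|\eta|=1$ we have $|G_0|\le1/(2\ell)$. The partial derivatives of $G_0$ with respect to $a$, $b$ and $|\eta|^2$ are bounded by $\Delta^{-1/2}$, $\ell^{-1}\Delta^{-1/2}$ and $1/(2\ell)$, respectively. This proves \eqref{Gbounds}.

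Write $e=\eps\langle\eta,P+[P,E]\rangle$. By \eqref{shear},
\[
\hat fG_0=-\frac{b^2}{\Delta}+\frac{2\ell^2a^2b^2}{\Delta^2}+\frac{be}{\Delta}\Big(1-\frac{2\ell^2a^2}{\Delta}\Big)+\frac{2s^2ab\,\langle\eta,\nabla b\rangle}{\Delta^2}.
\]
Using $2\ell|ab|\le\Delta$ and $2s|b|\le\Delta$, we deduce
\[
-\hat fG_0\ge1-3\,\frac{\ell^2a^2+s^2}{\Delta}-\frac{|e|}{2s}-\frac1\ell\,\frac{s^2|\nabla b|}{s^2+b^2}.
\]
On $K$ we have $|e|\le C\eps$ and $\ell^2a^2+s^2\le C\ell^2$. The second term is therefore at most $C\ell^2/(\ell^2+b^2)$ in absolute value. Finally, $F$ is tangent to spheres, so $|G_0\,\hat f\chi|\le C\eps/\ell\le C\eps/s$. Taking expectations proves \eqref{lower}.
\end{proof}

The third result says that a regular law does not concentrate on a quadric.

\begin{lemma}\label{quadric}
Suppose that $|\E\,\partial_{x_j}G|\le L^{-1}\|G\|_\infty$ for all $j$ and all $G\in C_c^\infty(\cM)$. Let $\phi$ be a smooth function on $\cM$ which is a polynomial of degree at most two in $x$. Then
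\[
\E\,\frac{t|\nabla\phi|}{t^2+\phi^2}\le\frac{2\pi d}{L}\qquad\text{for all }t>0 .
\]
\end{lemma}

\begin{proof}
Let $0\le\psi\in C_c^\infty(\cM)$. Apply the hypothesis to the primitive of $\psi$ in $x_j$, multiplied by a cutoff that tends to one. It follows that $\E\psi\le L^{-1}\sup\int\psi\,dx_j$, where the supremum is over the remaining variables. By Fatou's lemma this extends to all continuous $\psi\ge0$. Take $\psi=t|\partial_j\phi|/(t^2+\phi^2)$. Along each line, $\phi$ has at most two intervals of monotonicity, so $\int\psi\,dx_j\le2\pi$. Now sum over $j$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Assume \hyp{F}, \hyp{P}, \hyp{g}, and one of the following two conditions.

(i) $g$ has rank $d$, $\ \frac13<H\le\frac12$, and $\displaystyle\gamma=\frac{7-2H}{1+9H-2H^2}$.

(ii) $|H-\frac12|<1/N$ with $N=24\cdot16^k$, and $\displaystyle\gamma=\frac{N}{1+N\Hl}$.

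\noindent Then $\gamma\Hu<1$. Moreover, there is $c>0$, depending only on $F,E,g,H,d_1,d_2$, such that the exponent of \eqref{sde} with $f=F+\eps P$ satisfies
\[
\lambda\ge c\,\kappa^\gamma\qquad\text{whenever}\qquad \kappa\le c\,\eps^{\Hu}\quad\text{and}\quad \eps\le c\,\kappa^\gamma .
\]
\end{theorem}

\begin{proof}
The inequality $\gamma\Hu<1$ is equivalent to $4H^2-20H+5<0$ in case (i), and to $|H-\frac12|<1/N$ in case (ii). So it holds in both cases. The two conditions on $\kappa$ and $\eps$ imply $\kappa^{1-\gamma\Hu}\le c$ for $c\leq1$. Hence $\kappa$ and $\eps$ are small when $c$ is small.

Suppose that $\lambda<c\kappa^\gamma$. Since $\tau\le C\eps$, condition \eqref{iota} holds for
\[
\iota:=\bar c\,\kappa^\gamma,\qquad \bar c:=C_0c,
\]
where $C_0\ge1$ does not depend on $c$. For small $c$ we have $\eps\le\iota\le\frac12$, and Lemma \ref{mass} applies. Put $L:=\kappa\iota^{-\Hl}$. Since $\kappa\le\iota^{\Hu}$, we have $L\le1$. We will reach a contradiction when $c$ is small enough. All constants below are independent of $c$.

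\smallskip
\textbf{Step 1: case (i).} We use Proposition \ref{entropy}(i) with $M=1/L$. As $g$ has rank $d$, \eqref{reg} and Lemma \ref{quadric} give
\begin{equation}\label{nc1}
\E\,\frac{t|\nabla\phi|}{t^2+\phi^2}\le\frac CL\qquad\text{for }\phi=b\text{ and for }\phi=\partial_ib .
\end{equation}
If $x\in K$ and $|\nabla b|\le w\le c_0/2$, then $\|\nabla^2b\|\ge c_0/2$ by \eqref{nondeg}. Applying \eqref{nc1} to $\partial_ib$ with $t=w$ and summing over $i$, we obtain
\[
\bP(x\in K,\ |\nabla b|\le w)\le Cw/L .
\]
This bound is trivial for $w>c_0/2$. Splitting $q(t)$ according to whether $|\nabla b|\le w$, and using \eqref{nc1} for $b$, we find $q(t)\le C(w+t/w)/L$. With $w=\sqrt t$ this becomes
\[
q(t)\le C\sqrt t/L .
\]

Take $\ell=\delta L^2$ and $s=\delta^2L^3$ in Lemma \ref{test}. Then $q(\ell)\le C\sqrt\delta$. By \eqref{nc1}, the third term on the right of \eqref{lower} is at most $Cs/(\ell L)=C\delta$ in absolute value. We fix $\delta$ so small that
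\[
|\E\,\hat fG|\ge p_0/2-C\eps L^{-3}.
\]
On the other hand, $\nabla b$ is bounded on $K$. So \eqref{Gbounds} and \eqref{nc1} give
\[
\|\nabla G\|_2\le C\big(s^{-1}+\ell^{-1}(sL)^{-\frac12}\big)\le CL^{-4},\qquad \|\hat Y_jG\|_2\le CL^{-5}.
\]
We insert these bounds into \eqref{flux}, using $M=1/L$ and $\kappa\le\iota^{1/2}$. The result is
\begin{equation}\label{contra}
p_0/2\le C\big(\iota L^{-3}+\kappa\iota^{\frac12}L^{H-\frac92}\big).
\end{equation}
By the definition of $\gamma$,
\[
\kappa\iota^{\frac12}L^{H-\frac92}=\kappa^{H-\frac72}\,\iota^{(1+9H-2H^2)/2}=\bar c^{\,(1+9H-2H^2)/2}.
\]
Moreover $\gamma(1+3H)\ge3$ for $H\le\frac12$, so that $\iota L^{-3}=\iota^{1+3H}\kappa^{-3}\le\bar c^{\,1+3H}$. Thus \eqref{contra} fails for small $c$.

\smallskip
\textbf{Step 2: non-concentration in case (ii).} We use Proposition \ref{entropy}, with $M=1$ if $H\le\frac12$. Since $\kappa\le\iota^{\Hu}$, \eqref{flux} and \eqref{flux2} show that for $G$ supported over a fixed ball
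\begin{equation}\label{flux3}
|\E\,\hat fG|\le C\iota\,\|G\|_{C^1}.
\end{equation}
Let $\iota^{1/3}\le t\le1$. If in addition $|G|\le Ct$ and $\|G\|_{C^1}\le C$, then
\begin{equation}\label{both}
|\E\,\hat UG|\le Ct^{\frac34}/L\qquad\text{for all }U\in\{f,g_1,\dots,g_m\}.
\end{equation}
For $U=f$ this follows from \eqref{flux3}. For $U=g_j$ it follows from \eqref{reg} or \eqref{reg2}, because $H<\frac23$.

We now propagate smallness along brackets, in the spirit of Norris' lemma \cite{Nor}. Let $\cY_0=\{f\}$, and let $\cY_{j+1}$ consist of the fields $[U,Y]$ with $Y\in\cY_j$ and $U$ as in \eqref{both}. Put $\phi_Y=\langle\eta,Y(x)\rangle/|\eta|$. By \hyp{g} there is $c_0>0$ such that, for small $\eps$,
\begin{equation}\label{span}
\max_{j\le k}\ \max_{Y\in\cY_j}|\phi_Y|\ge c_0\quad\text{on }K\times S^{d-1}.
\end{equation}
Let $\chi\ge0$ be a fixed cutoff that equals one on $K$. For $Y\in\cY_j$ with $j<k$, consider
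\[
G=\chi\,\phi_{[U,Y]}\;t\arctan(\phi_Y/t).
\]
By \eqref{lift} we have $\hat U\phi_Y=\phi_{[U,Y]}+O(|\phi_Y|)$, and hence
\[
\hat UG=\chi\,\phi_{[U,Y]}^2\,\frac{t^2}{t^2+\phi_Y^2}+O(t).
\]
It follows from \eqref{both} that
\begin{equation}\label{onestep}
\bP\big(x\in K,\ |\phi_Y|\le t,\ |\phi_{[U,Y]}|>t^{\frac14}\big)\le Ct^{\frac14}/L .
\end{equation}

Put $t_j=t^{4^{-j}}$. Suppose that $t_k<c_0$, $x\in K$ and $|b|\le t$. By \eqref{span} there are $j<k$, $Y\in\cY_j$ and $U$ with $|\phi_Y|\le t_j$ and $|\phi_{[U,Y]}|>t_{j+1}$. Summing \eqref{onestep} over these finitely many possibilities gives
\[
\bP(x\in K,\ |b|\le t)\le Ct_k/L .
\]
This bound is trivial if $t_k\ge c_0$. Since $q(t)\le\bP(x\in K,\ |b|\le\sqrt t)+t$, we conclude that
\begin{equation}\label{nc2}
q(t)\le Ct^{1/r}/L\qquad\text{for }\iota^{\frac13}\le t\le1,\quad\text{where } r:=2\cdot4^k .
\end{equation}

\smallskip
\textbf{Step 3: conclusion in case (ii).} Take $\ell=(\delta L)^r$ and $s=(\delta L\ell)^r$ with $\delta\le1$. Then $s\ge\ell s\ge(\delta L)^{2r^2}$. We have $N=6r^2$, and the definition of $\gamma$ gives
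\[
\iota=\bar c^{\,1+N\Hl}L^N .
\]
For fixed $\delta$ and small $c$ we therefore have $s\ge\iota^{1/3}$. By \eqref{nc2}, the second and third terms on the right of \eqref{lower} are together at most $C(q(\ell)+q(s)/\ell)\le C\delta$ in absolute value. We fix $\delta$ so that this is at most $p_0/2$. Then \eqref{lower}, \eqref{flux3} and \eqref{Gbounds} give
\[
p_0/2\le\frac{C\eps}{s}+\frac{C\iota}{\ell s}\le C\iota L^{-N}=C\,\bar c^{\,1+N\Hl}.
\]
This fails for small $c$, and the proof is complete.
\end{proof}

We now return to the original variables.

\begin{corollary}\label{fluidcor}
Let $F$ be homogeneous quadratic and satisfy \hyp{F} and \hyp{g}. Let $A$ be a matrix with positive definite symmetric part. In each of the following cases there is $c>0$ such that the exponent of \eqref{fluid} satisfies $\lambda\ge c\nu^\theta$ for all small $\nu>0$, and $\theta<1$.

(i) $h=0$, the pair $H,\gamma$ is as in either case of Theorem \ref{main}, and
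\[
\theta=\frac{\Hu\big((1+H)\gamma-1\big)}{1+H-\Hu}.
\]

(ii) $h\in\R^d$ is arbitrary, $g$ has rank $d$, $\ \frac5{12}\le H\le\frac12$, and
\[
\theta=\frac{6-4H}{1+9H-2H^2}.
\]

\noindent For $H=\frac12$ and $g$ of rank $d$, these exponents are $\frac25$ and $\frac45$.
\end{corollary}

\begin{proof}
By self-similarity of $X$, the process $y_t=u_{t/R}/R$ solves \eqref{sde} with $f=F+\eps P$, where
\[
\eps=\nu/R,\qquad \kappa=R^{-1-H},\qquad P(y)=-Ay+h/(\nu R).
\]
The exponent of $u$ is $R$ times that of $y$. So it is at least $cR^{1-(1+H)\gamma}$ whenever Theorem \ref{main} applies.

In case (i), choose $R$ so that $\kappa=c\eps^{\Hu}$. Then $R\asymp\nu^{-\Hu/(1+H-\Hu)}$. Since $\gamma\Hu<1$, we have $\theta<1$, and $\eps\le c\kappa^\gamma$ for small $\nu$.

In case (ii), choose $R=1/\nu$ and take $\gamma$ from Theorem \ref{main}(i). Then $P$ does not depend on $\nu$, $\eps=\nu^2$ and $\kappa=\nu^{1+H}$. We have $(1+H)\gamma-1=\theta$, and $\theta<1$ because $2H^2-13H+5<0$ on $[\frac5{12},\frac12]$. Both conditions of the theorem therefore hold for small $\nu$.
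\end{proof}

\begin{example}[Fluid models revisited]\label{fluidrev}
Corollary \ref{fluidcor} applies to the Lorenz-96 model in every dimension $d\ge4$. It also applies to the Galerkin Navier--Stokes equations in two and three space dimensions, for every truncation $n\ge2$. By Theorem \ref{attractor}, their random attractors are chaotic at small viscosity. When $h=0$, the deterministic attractor is the origin, so the chaos is created by the noise.
\end{example}

\begin{example}[Lorenz system revisited]\label{lorenzrev}
Let $\frac13<H\le\frac12$, let $g$ have rank three, and take $\gamma<2$ from Theorem \ref{main}(i). Perturb \eqref{lorenz} by the noise $\kappa R^{1+H}{\rm diag}(1,R,R)\,g\,dX$. The scaling of Example \ref{lorenzex} shows that
\[
\lambda\ge cR\kappa^\gamma\qquad\text{whenever}\qquad R\ge\sqrt\rho\quad\text{and}\quad (cR)^{-1/\gamma}\le\kappa\le cR^{-1/2},
\]
where $c$ does not depend on $\rho$. This range of $\kappa$ is non-empty for large $R$. The estimate covers both strong fractional noise at fixed parameters and the limit of large Rayleigh numbers $\rho=R^2$.
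\end{example}

\subsection{The Lorenz system under strong Brownian noise}

In Example \ref{lorenzrev} the shape of the noise changes with its intensity. For a fixed noise matrix, the nonlinearity that dominates is $(0,-u_1u_3,u_1u_2)$. It has the linear first integral $u_1$, so Theorem \ref{main} does not apply. In the Brownian case, Proposition \ref{entropy} still settles the question.

\begin{theorem}\label{lorenzthm}
Let $\sigma,\rho,\beta>0$, let $H=\frac12$, and let $g$ have rank three. Then the exponent of the Lorenz system \eqref{lorenz} with noise $\kappa g\,dX$ tends to $+\infty$ as $\kappa\to\infty$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} Subtract $\rho+\sigma$ from the third coordinate and divide the state by $\kappa$. This does not change the exponent. The equation becomes $dy=f(y)dt+g\,dX$ with
\[
f(x)=\big(\sigma(x_2-x_1),\ -\sigma x_1-x_2-\kappa x_1x_3,\ \kappa x_1x_2-\beta x_3-\beta(\rho+\sigma)/\kappa\big).
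\]
Condition \eqref{class} holds uniformly in $\kappa\ge1$. By It\^o's formula, the second moments of the stationary laws $\pi$ in Proposition \ref{entropy} are uniformly bounded.

Suppose that $\lambda$ stays bounded along a sequence $\kappa\to\infty$. Then we can apply Proposition \ref{entropy} with a fixed $\iota$. In the covector coordinates $\zeta=(\eta_1,\kappa\eta_2,\kappa\eta_3)$ we have $\hat f=\kappa\cR+\cS+O(1/\kappa)$. Here
\[
\cR=x_1(x_2\partial_{x_3}-x_3\partial_{x_2})-(\sigma\zeta_1+x_1\zeta_3)\partial_{\zeta_2}+x_1\zeta_2\partial_{\zeta_3},
\]
and $\cS$ is a smooth vector field, linear in $\zeta$ and independent of $\kappa$, with
\[
\cS\zeta_1=\sigma\zeta_1+x_3\zeta_2-x_2\zeta_3 .
\]
We normalize $|\zeta|=1$ and pass to a limit point $(x,\zeta)$ in law. By \eqref{reg} and \eqref{flux}, for all $G\in C^\infty_c(\cM)$,
\begin{equation}\label{limit}
|\E\nabla G|\le C\|G\|_2,\qquad \E\,\cR G=0,\qquad |\E\,\cS G|\le C\|\nabla G\|_2\ \text{ if }\cR G=0 .
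\end{equation}
In particular the limit law is invariant under the flow of $\cR$. Lemma \ref{quadric} shows that $x_1\ne0$ almost surely, and that $x_3\zeta_2-x_2\zeta_3\ne0$ almost surely on $\{\zeta_1=0\}$.

\smallskip
\textbf{Step 2.} We claim that $\bP(\zeta_1=0)=0$. For $x_1\neq0$ put
\[
\tilde\zeta=\zeta_3+\frac{\sigma\zeta_1}{x_1},\qquad n=(\zeta_1^2+\zeta_2^2+\tilde\zeta^2)^{\frac12},\qquad w=\frac{x_3\zeta_2-x_2\tilde\zeta}{n},\qquad \phi=\frac{\zeta_1}{n}.
\]
The field $\cR$ rotates $(x_2,x_3)$ and $(\zeta_2,\tilde\zeta)$ with the same angular velocity $x_1$. Hence $\cR w=\cR\phi=0$. Let $\chi\ge0$ be a smooth function of $x_1$ and $x_2^2+x_3^2$ with compact support in $\{x_1\ne0\}$, and put $G=\chi w\,t\arctan(\phi/t)$.

On the support of $\chi$ we have $\nabla\phi=O(|\phi|)$ and $\cS\phi=w+O(|\phi|)$. Therefore
\[
\cR G=0,\qquad \nabla G=O(t),\qquad \cS G=\chi w^2\frac{t^2}{t^2+\phi^2}+O(t).
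\]
Letting $t\to0$ in \eqref{limit} gives $\E[\chi w^2;\,\zeta_1=0]=0$. By Step 1, $w\neq0$ almost surely on $\{\zeta_1=0\}$. Since $\chi$ is arbitrary, the claim follows.

\smallskip
\textbf{Step 3.} Stationarity of $\pi$ passes to the limit and gives
\[
\E\big[\sigma(x_2-x_1)\psi'(x_1)+\tfrac12(gg^{\rm T})_{11}\psi''(x_1)\big]=0\qquad\text{for }\psi\in C_c^\infty(\R).
\]
Invariance under $\cR$ implies $\E[x_2\mid x_1]=0$. So $x_1$ has the stationary law of a non-degenerate Ornstein--Uhlenbeck process, with a Gaussian density $p$.

Let $\psi(\zeta)$ be smooth, take values in $[0,1]$, and vanish near $\{\zeta_1=0\}$. Put $p_\psi(r)=p(r)\,\E[\psi\mid x_1=r]$. By the first inequality in \eqref{limit}, there is $S\in L^2$ with $\E\,\partial_{x_1}G=-\E[SG]$ for all test functions. Hence $p_\psi$ is absolutely continuous, and for every interval $I$
\begin{equation}\label{holder}
\int_I|p_\psi'|\le\E\big[|S|;\,x_1\in I\big]\le C|I|^{\frac12},
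\end{equation}
with $C$ independent of $\psi$.

Given $x_1=r\neq0$, the flow of $\cR$ rotates the point $(\zeta_2,\zeta_3)/\zeta_1$ about $(0,-\sigma/r)$, and it preserves the conditional law. In these coordinates the support of $\psi$ is bounded, so it is seen from the centre of rotation under an angle $O(|r|)$. Thus $\E[\psi\mid x_1=r]=O(|r|)$ and $p_\psi(0)=0$. By \eqref{holder}, $p_\psi(r)\le C|r|^{1/2}$.

Now let $\psi\uparrow\one_{\zeta_1\ne0}$. By Step 2 we obtain $p(r)\le C|r|^{1/2}$ almost everywhere. This is impossible for a Gaussian density.
\end{proof}

\section{Appendix}

\subsection{Fractional noise and the random setting}\label{setting}

Let $\Omega$ be the space of continuous paths $\omega:\R\to\R^m$ with $\omega_0=0$. It carries the law $\bP$ of two-sided fractional Brownian motion and the ergodic shift $\theta_t\omega=\omega_{t+\cdot}-\omega_t$. An invariant measure of $\varphi$ is a probability measure on $\Omega\times\R^d$, with first marginal $\bP$, that is invariant under $\Theta_t(\omega,y)=(\theta_t\omega,\varphi(t,\omega)y)$.

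We now describe the approximation used in Proposition \ref{entropy}. For $H\ne\frac12$ define a measure $\mathfrak m$ on $(0,\infty)$ by
\[
\mathfrak m(d\mu)=\frac{H}{\Gamma(1-2H)}\,\mu^{-1-2H}d\mu\ \ \text{if }H<\tfrac12,\qquad
\mathfrak m(d\mu)=\frac{H(2H-1)}{\Gamma(2-2H)}\,\mu^{1-2H}d\mu\ \ \text{if }H>\tfrac12 .
\]
In these two cases, respectively,
\begin{equation}\label{covariance}
2\int(1-e^{-\mu t})\,\mathfrak m(d\mu)=t^{2H},\qquad\int e^{-\mu t}\,\mathfrak m(d\mu)=H(2H-1)t^{2H-2}.
\end{equation}
For $n\ge2$ put $\mu_i=i/n$ and $c_i^2=\mathfrak m([\mu_i,\mu_{i+1}])$, where $1\le i\le n^2$. For $H=\frac12$ take the single term $\mu_1=1/n$, $c_1^2=n/2$.

Let $X^n$ be the noise built from these data in Step 1 of the proof of Proposition \ref{entropy}. Let $Z^{(n)}=\sum_{\mu_i>M}c_iZ^i$ if $H<\frac12$, and $Z^{(n)}=0$ otherwise. Fix a smooth cutoff $0\le\chi\le1$ with compact support that equals one near the origin. Denote by $y^n$ and $J^n$ the solution of \eqref{sde} and its Jacobian matrix, with drift $\chi(\cdot/n)f$ and noise $X^n$. The initial value $y_0$ is independent of the processes $Z^i$.

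\begin{lemma}\label{fisher}
Fix $T>0$.

(i) As $n\to\infty$, the process $(y^n,J^n,Z^{(n)})$ converges in law, uniformly on $[0,T]$, to $(y,J,Z)$. Here $y$ solves \eqref{sde}, and $Z$ is stationary and Gaussian. The suprema over $[0,T]$ of $|y^n|$, $|Z^{(n)}|$ and $\log\|(J^n)^{\pm1}\|$ are bounded in every $L^p$.

(ii) For each $n$ there are random vectors $S_i$ satisfying the identity in \eqref{ibp}, and
\[
\limsup_{n\to\infty}\sum_i\mu_i\,\E_T|S_i|^2\le\frac1T\Big(C+\E|y_T|^2+d\,\E\log\|J_T^{-1}\|\Big),
\]
where $C$ depends only on the law of $y_0$. For test functions that do not depend on $\eta$, the same holds, for other vectors $S_i$, with $\tau T$ in place of $d\,\E\log\|J_T^{-1}\|$.
\end{lemma}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{fisher}]
(i) By \eqref{covariance}, the covariances of $(X^n,Z^{(n)})$ converge, and those of $X^n$ converge to the covariance of $X$. The increments have variance at most $C|t-s|^{2H}$, uniformly in $n$. These Gaussian processes therefore converge in law in $C[0,T]$, and their suprema have uniform Gaussian tails.

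Put $v=y^n-\kappa gX^n$. Since $f$ is quadratic and satisfies \eqref{class},
\[
\tfrac{d}{dt}|v|^2\le C(1+|X^n|)|v|^2+C(1+|X^n|)^3 .
\]
Gronwall's lemma bounds all moments of $\sup|y^n|$. Moreover $\log\|(J^n_t)^{\pm1}\|\le C\int_0^t(1+|y^n_s|)\,ds$. The convergence follows because the solution and its Jacobian matrix depend continuously on the driving path, and the cutoff is eventually inactive on bounded sets.

(ii) We drop the index $n$. The process with generator \eqref{generator} has additive noise, and its drift is the sum of a linear field and a smooth field with bounded derivatives. Its flow consists of diffeomorphisms whose derivatives are bounded on $[0,T]$. The initial density is a positive Schwartz function. The change of variables formula then shows that the density $p_t$ is also a positive Schwartz function, uniformly on $[0,T]$.

Let $\mathfrak h_t=-\int p_t\log p_t$. The first order part of $\cL$ has divergence $\dv\hat f-m\sum_i\mu_i$. The Fokker--Planck equation gives
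\begin{equation}\label{debruijn}
\mathfrak h_T-\mathfrak h_0\ge\int_0^T\E\Big[\dv\hat f+\sum_i\mu_i\big(|D_i\log p_t|^2-m\big)\Big]dt .
\end{equation}
To justify this, differentiate $\int p_t\log(p_t+\delta)$ in time, integrate by parts, and let $\delta\to0$ using Fatou's lemma.

Put $S_i=D_i\log p_t+Z^i$. Integration by parts gives the identity in \eqref{ibp}. Since $Z^i$ is standard Gaussian, it also gives
\[
\E|S_i|^2=\E|D_i\log p_t|^2-m .
\]
An invertible matrix $\Lambda$ acts on the sphere with Jacobian $|\det\Lambda|/|\Lambda\eta|^d$. We take $\Lambda=J_T^{-\rm T}$ and multiply by the Jacobian $\det J_T$ in the base. Liouville's formula then yields
\[
\int_0^T\dv\hat f\,dt=-d\log|J_T^{-\rm T}\eta_0|\ge-d\log\|J_T^{-1}\| .
\]
By subadditivity, $\mathfrak h_T$ is at most the entropy of $(Z^i_T)_i$ plus the entropy of $(y_T,\eta_T)$, and the latter is at most $C+\E|y_T|^2$. At time zero the two parts are independent, and the entropy of $(Z^i_t)_i$ does not depend on $t$. Hence $\mathfrak h_T-\mathfrak h_0\le C+\E|y_T|^2$, with $C$ independent of $n$.

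The bound now follows from \eqref{debruijn} and part (i). For the last assertion, apply the same argument to the Markov process $(y,(Z^i))$. There the integrated divergence is $\log\det J^n_T$, whose expectation tends to $-\tau T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attractor}]
By \eqref{apriori}, the time averages of the laws of $(\theta_t\omega,y_t)$ are tight. Any limit point $\varrho$ is an invariant measure of $\varphi$, and $|y|$ has finite moments under $\varrho$.

Put $\ell_s(\omega,y)=\log\|D\varphi(s,\omega)y\|$. This function is continuous, and it is uniformly integrable under the averaged laws. Cut $[0,T]$ at the points $t_0+js$, use submultiplicativity, and average over $t_0\in[0,s]$. This gives
\[
\E\log\|J_T\|\le\frac1s\int_0^T\E\,\ell_s(\theta_t\omega,y_t)\,dt+C_s .
\]
Consequently $\lambda\le\frac1s\int\ell_s\,d\varrho$ for every $s>0$. By the subadditive ergodic theorem, the mean of the top exponent under $\varrho$ is at least $\lambda$. So some ergodic component of $\varrho$ has exponent at least $\lambda$. We may choose it with finite moments, and with first marginal $\bP$, because $\bP$ is ergodic.

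If $H=\frac12$ and the stationary law $\pi$ is unique, the Markov property gives $\int\ell_s\,d\varrho=\int\E\,\ell_s(\cdot,y)\,\pi(dy)$. Dividing by $s$ and letting $s\to\infty$ proves the last assertion of the theorem.

It remains to find the curve. We use the unstable manifold theorem \cite[Section 6]{Rue}. Its hypotheses are that an ergodic measure has a positive exponent, and that $\log^+$ of the $C^2$ norm of the time-one map on the unit ball around $y$ is integrable. Its conclusion is that almost every $(\omega,y)$ lies on a $C^1$ disc of positive dimension, whose points have backward orbits that approach the backward orbit of $y$ exponentially fast.

The integrability hypothesis holds by \eqref{apriori}, because $Df$ grows linearly and $D^2f$ is constant. The backward orbit of $y$ grows subexponentially by the ergodic theorem, and so do the backward orbits of all points of the disc. By \cite[Proposition 11]{DJ}, such an orbit lies in the pullback absorbing set at every negative integer time. The attractor is the intersection of the pullback images of this set \cite[Theorem 15]{DJ}. Hence the disc is contained in $\cA(\omega)$.
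\end{proof}

\begin{thebibliography}{99}

\bibitem{Bax} P.~H. Baxendale. Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms. \emph{Probab. Theory Related Fields} 81 (1989), 521--554.

\bibitem{BG} P.~H. Baxendale and L. Goukasian. Lyapunov exponents for small random perturbations of Hamiltonian systems. \emph{Ann. Probab.} 30 (2002), 101--134.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.} 227 (2022), 429--516.

\bibitem{BPS} J. Bedrossian and S. Punshon-Smith. Chaos in stochastic 2d Galerkin-Navier--Stokes. \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{BGV} A. Blessing and M. Ghani Varzaneh. Synchronization by noise for stochastic differential equations driven by fractional Brownian motion. arXiv:2603.12774, 2026.

\bibitem{CC} P. Carmona and L. Coutin. Fractional Brownian motion and the Markov property. \emph{Electron. Commun. Probab.} 3 (1998), 95--107.

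\bibitem{CE} D. Chemnitz and M. Engel. Positive Lyapunov exponent in the Hopf normal form with additive noise. \emph{Comm. Math. Phys.} 402 (2023), 1807--1843.

\bibitem{CZH} M. Coti Zelati and M. Hairer. A noise-induced transition in the Lorenz system. \emph{Comm. Math. Phys.} 383 (2021), 2243--2274.

\bibitem{CF} H. Crauel and F. Flandoli. Additive noise destroys a pitchfork bifurcation. \emph{J. Dynam. Differential Equations} 10 (1998), 259--274.

\bibitem{DJ} L.~H. Duc and J. Jost. Strong Lyapunov functions for rough systems. arXiv:2508.14559, 2025.

\bibitem{EM} W. E and J.~C. Mattingly. Ergodicity for the Navier--Stokes equation with degenerate random forcing: finite-dimensional approximation. \emph{Comm. Pure Appl. Math.} 54 (2001), 1386--1402.

\bibitem{FGS} F. Flandoli, B. Gess and M. Scheutzow. Synchronization by noise. \emph{Probab. Theory Related Fields} 168 (2017), 511--556.

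\bibitem{Fur} H. Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.

\bibitem{HS} P. Harms and D. Stefanovits. Affine representations of fractional processes with applications in mathematical finance. \emph{Stochastic Process. Appl.} 129 (2019), 1185--1228.

\bibitem{Led} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{Nor} J. Norris. Simplified Malliavin calculus. In \emph{S\'eminaire de Probabilit\'es XX}, Lecture Notes in Math. 1204, Springer, 1986, 101--130.

\bibitem{Rob} K.~A. Robbins. Periodic solutions and bifurcation structure at high $R$ in the Lorenz model. \emph{SIAM J. Appl. Math.} 36 (1979), 457--472.

\bibitem{Rom} M. Romito. Ergodicity of the finite dimensional approximation of the 3D Navier--Stokes equations forced by a degenerate noise. \emph{J. Stat. Phys.} 114 (2004), 155--177.

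\bibitem{Rue} D. Ruelle. Characteristic exponents and invariant manifolds in Hilbert space. \emph{Ann. of Math.} 115 (1982), 243--290.

\end{thebibliography}

\end{document}
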